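# Exact asymptotics of optimal linear interpolation for arbitrary convex functions, and Gruber's formula for arbitrary convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babenko, Babenko and Skorokhodov found the exact asymptotics of the optimal weighted $L_p$-error of linear spline interpolation for bivariate $C^2$ functions with positive Hessian. We prove that, for $0<p<\infty$, their formula holds for every convex function, with the Alexandrov Hessian in place of the classical one. The result extends to all dimensions and to unbounded measurable weights. It also holds for $p=\infty$ under a weak continuity condition, which cannot simply be dropped. As a consequence we prove the conjecture that Gruber's formula for best volume approximation by inscribed polytopes holds for all convex bodies.

## 1. Introduction

Throughout, $|\cdot|$ denotes Lebesgue measure or the Euclidean norm, $\#$ denotes cardinality, and
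$$0<p\le\infty,\qquad \frac1\tau=\frac1p+\frac2d .$$
Triangulations are finite and face-to-face, with no restriction on the size or shape of the simplices. We write $\Pi_{\mathcal T}f$ for the piecewise linear interpolant of $f$ on a triangulation $\mathcal T$ of $D\subset\mathbb R^d$. For a weight $\Omega\ge0$, put
$$E_n=\inf\{\|\Omega(\Pi_{\mathcal T}f-f)\|_{L_p(D)}:\ \mathcal T\text{ has at most }n\text{ vertices}\}.$$
For $d=2$, let $R_N$ be the same infimum over triangulations with $N$ triangles. Let $C_p^+$ be the infimum of the $L_p$-error of linear interpolation of $x^2+y^2$ over triangles of unit area.

### Known results

Babenko, Babenko and Skorokhodov [4] proved that
$$\lim_{N\to\infty}NR_N=\frac{C_p^+}{2}\,\big\|\Omega\sqrt{\det\nabla^2f}\,\big\|_{L_\tau(D)} \tag{1}$$
for $D=[0,1]^2$, $p<\infty$, continuous $\Omega>0$, and $f\in C^2(D)$ with $\det\nabla^2f>0$. They also showed that $C_p^+$ is attained by the equilateral triangle. The case $p=\infty$ is in [2].

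Babenko, Babenko, Parfinovych and Skorokhodov [3] allowed $\det\nabla^2f\ge0$, for $p\ge1$, in the more general setting of asymmetric approximation. Mirebeau [16] treated Hessians of any signature, with a lower bound for meshes of diameter $O(N^{-1/2})$. For results in higher dimensions see Chen and Xu [10], Chen, Sun and Xu [9] and, for approximation from below, Baêta [5]. All these results assume that $f$ is $C^2$.

The geometric counterpart concerns a convex body $K\subset\mathbb R^{d+1}$ with Gauss curvature $\kappa$ and surface measure $\sigma$. Let $v_n(K)$ be the minimum of $|K\setminus P|$ over polytopes $P\subset K$ with at most $n$ vertices. For $C^2$ bodies with $\kappa>0$, Gruber [13] proved
$$\lim_{n\to\infty}n^{2/d}v_n(K)=\frac{\mathrm{del}_d}{2}\Big(\int_{\partial K}\kappa^{1/(d+2)}\,d\sigma\Big)^{(d+2)/d}, \tag{2}$$
where $\mathrm{del}_d$ depends only on $d$. This extended work of L. Fejes Tóth and of McClure and Vitale. Böröczky [7] proved (2) for all $C^2$ bodies, and Ludwig [15] proved it for all planar bodies.

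For general bodies in higher dimensions, Schütt's floating body algorithm gives the upper bound with a non-sharp constant [17, Corollary 3.5]. Prochno, Schütt and Werner [17, §3] record it as "generally conjectured" that (2) holds for arbitrary convex bodies, with the generalized Gauss curvature.

### New results

By Alexandrov's theorem, a convex function has a second-order Taylor expansion at almost every point. From now on $\nabla^2f$ is the matrix in that expansion, and $\omega_f$ is the modulus of continuity of $f$.

**Theorem 1.** *For $d\ge1$ and $0<p\le\infty$ there is a constant $c_{d,p}\in(0,\infty)$ with the following property. Let $D\subset\mathbb R^d$ be a convex polytope with nonempty interior, let $f:D\to\mathbb R$ be any convex function, and let $\Omega\ge0$. Assume one of the following.*

* **(A)** *$p<\infty$, and $\Omega\in L_r(D)$ for some $r>p$.*
* **(B)** *$p=\infty$, $\Omega$ is continuous, and $\int_0^1\sqrt{\omega_f(t)}\,\frac{dt}t<\infty$.*

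*Then $I=\int_D\big(\Omega\,(\det\nabla^2f)^{1/d}\big)^\tau dx$ is finite, and*
$$\lim_{n\to\infty}n^{2/d}E_n=c_{d,p}\,I^{1/\tau}.$$

In case (A), $f$ may have a dense set of creases, an unbounded gradient, or discontinuities on $\partial D$. Case (B) includes every Hölder continuous convex function. Continuity alone is not enough for $p=\infty$ (Section 8).

**Theorem 2.** *Let $D\subset\mathbb R^2$ be a polygonal region, not necessarily convex. Let $f$ be convex on every segment contained in $D$, and assume (A) or (B). Then (1) holds. Moreover $c_{2,p}=C_p^+/4$.*

A function satisfying the hypotheses of [4] is convex or concave, so Theorem 2 contains the main theorem of [4].

Let $h_K$ be the support function of $K$. Its curvature function $s_K(u)=\det(\nabla^2h_K(u)|_{u^\perp})$ is defined almost everywhere on $S^d$.

**Theorem 3.** *Let $K\subset\mathbb R^{d+1}$ be an arbitrary convex body.*

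1. *Formula (2) holds, with $\kappa$ the generalized Gauss curvature.*
2. *For $0<p\le\infty$, with the infimum over polytopes $P\supset K$ having at most $n$ facets,*
$$\lim_{n\to\infty}n^{2/d}\inf_P\|h_P-h_K\|_{L_p(S^d)}=c_{d,p}\Big(\int_{S^d}s_K^{\tau/d}\,du\Big)^{1/\tau}.$$

Part 1 is the conjecture quoted above. Part 2 covers the mean width deviation ($p=1$) and the Hausdorff distance ($p=\infty$).

### Method

The proofs for smooth functions freeze the Hessian on patches containing an unbounded number of vertices. Our patches have diameter of order $n^{-1/d}$, and at this scale Alexandrov's expansion is accurate enough. Egorov's theorem leaves an exceptional set of small measure. Lemma 8 shows that the error on such a set can be repaired with few extra vertices, even in the uniform norm. We work with convex envelopes, for which adding a point never increases the error.

The overall scheme parallels the proof of Zador's quantization theorem [12]. Lemma 8 is a localized form of the bound of Dudley [11] and Bronshtein–Ivanov [8]. Its proof draws on cap coverings [6] and on the pairing of primal and dual volumes used by Arya, da Fonseca and Mount [1]. The graded decomposition near $\partial D$ resembles those used in entropy estimates for convex functions [14].

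## 2. Convex envelopes

For $X\subset D$ put
$$f_X(x)=\inf\Big\{\sum\lambda_if(v_i):\ v_i\in X,\ \lambda_i\ge0,\ \sum\lambda_i=1,\ \sum\lambda_iv_i=x\Big\},\qquad e[f,X]=f_X-f .$$
Write $q_A(x)=\frac12x\cdot Ax$, $q=q_{\mathrm{Id}}$ and $U=[0,1]^d$. The following facts are immediate.

* **(E1)** The function $f_X$ is convex, $f_X\ge f$, and $f_X=f$ on $X$. It decreases as $X$ grows. It dominates every convex function that is at most $f$ on $X$.
* **(E2)** Adding an affine function to $f$ does not change $e[f,X]$. If $|f-g|\le\delta$ on $\operatorname{conv}X$, then $|e[f,X]-e[g,X]|\le2\delta$ there.
* **(E3)** We have $e[q_A,X](x)=\inf\sum\lambda_iq_A(v_i-x)$, which is monotone in $A$. If $X$ contains the vertices of a cube of side $s$, then $e[q,X]\le ds^2/8$ on that cube.

If $\mathcal T$ has vertex set $V$, then $\Pi_{\mathcal T}f\ge f_V$. Conversely, let $V\subset D$ be finite and contain the vertex set $\operatorname{vert}D$. Project the lower faces of $\operatorname{conv}\{(v,f(v)):v\in V\}$ to $D$, and refine the resulting subdivision to a triangulation $\mathcal T$ without new vertices. Then $\Pi_{\mathcal T}f=f_V$. This standard observation (cf. [10]) gives
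$$E_n=\inf\{\|\Omega\,e[f,V]\|_p:\ \operatorname{vert}D\subset V\subset D,\ \#V\le n\}.$$

We also use the version in which all boundary points are free:
$$E_n^0=\inf\{\|\Omega\,e[f,V\cup\partial D]\|_p:\ V\subset\operatorname{int}D,\ \#V\le n\}\le E_n .$$
We shall prove Theorem 1 for both $E_n$ and $E_n^0$.

**Lemma 4 (localization).** *Let $Q$ be a convex body, and let $x=\sum\lambda_iv_i\in\operatorname{int}Q$ be a convex combination of points of a set $X$. If $f$ is convex on $Q$ and on each segment $[x,v_i]$, then*
$$\sum\lambda_if(v_i)\ge f_{(X\cap\operatorname{int}Q)\cup\partial Q}(x).$$

*Proof.* Let $t_i\in(0,1]$ be maximal with $v_i'=x+t_i(v_i-x)\in Q$. Then $v_i'\in(X\cap\operatorname{int}Q)\cup\partial Q$. Put $\theta=\sum\lambda_i/t_i\ge1$ and $\lambda_i'=\lambda_i/(\theta t_i)$. Then $x=\sum\lambda_i'v_i'$ is a convex combination, and
$$0\le\sum\lambda_i'\big(f(v_i')-f(x)\big)\le\theta^{-1}\sum\lambda_i\big(f(v_i)-f(x)\big).$$
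Since $\theta\ge1$, the claim follows. ∎

Let $a_n$ and $a_n^0$ be $E_n$ and $E_n^0$ for $f=q$, $D=U$, $\Omega=1$. Define
$$c=c_{d,p}=\inf_{n\ge2^d}n^{2/d}a_n .$$

**Lemma 5.** *We have $0<c<\infty$ and $\liminf n^{2/d}a_n^0\ge c$.*

*Proof.* Finiteness is clear. Let $\upsilon_d$ be the volume of the unit ball. If $\#V\le n$, then $\operatorname{dist}(\cdot,V)\ge(2n\upsilon_d)^{-1/d}$ on at least half of $U$. Since $e[q,V]\ge\frac12\operatorname{dist}(\cdot,V)^2$ by (E3), we get $c>0$.

Let $k=\lceil n^{1/d}\log n\rceil$ and $\Gamma=\partial U\cap k^{-1}\mathbb Z^d$. Then $\#\Gamma=o(n)$. By (E3), the convex function $q_{V\cup\Gamma}-d/(8k^2)$ is at most $q$ on $V\cup\partial U$. So (E1) gives
$$e[q,V\cup\Gamma]\le e[q,V\cup\partial U]+d/(8k^2).$$
The left side has $L_p$-norm at least $c(n+\#\Gamma)^{-2/d}$, and $k^{-2}=o(n^{-2/d})$. The claim follows because $\|\cdot\|_p^{\min(p,1)}$ is subadditive. ∎

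We use Hölder's inequality in the form
$$\big\|(b_it_i^{-2/d})_i\big\|_{\ell_p}\ge\Big(\sum b_i^\tau\Big)^{1/\tau}\Big(\sum t_i\Big)^{-2/d}\qquad(b_i\ge0,\ t_i>0). \tag{3}$$
Equality holds when $t_i$ is proportional to $b_i^\tau$.

## 3. Local analysis and the lower bound

Call a compact set $Z\subset\operatorname{int}D$ *regular* if $|Z|>0$ and, uniformly in $x\in Z$,
$$f(x+y)=f(x)+\nabla f(x)\cdot y+q_{\nabla^2f(x)}(y)+o(|y|^2)\qquad(y\to0).$$

**Lemma 6.** *Let $Z$ be regular, let $B$ be positive definite, and let $0<\eta<c$. Put $\beta=(\det B)^{1/d}|Z|^{1/\tau}$.*

1. *Suppose $\nabla^2f\le B$ on $Z$, and let $t>0$. There are sets $V_n\subset D$ with $\#V_n\le(t+o(1))n$ and*
$$\limsup n^{2/d}\|e[f,V_n]\|_{L_p(Z)}\le(c+\eta)\beta t^{-2/d}.$$
2. *Suppose $\nabla^2f\ge B$ on $Z$. Let $O$ be open, with $Z\subset O\subset\operatorname{int}D$. Let $X_n\subset D$ satisfy $t_n:=\#(X_n\cap O)/n\le1$. Then*
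$$n^{2/d}\|e[f,X_n]\|_{L_p(Z')}\ge(c-\eta)\beta(t_n+\eta)^{-2/d}-o(1),$$
*where $Z'=Z$ if $p<\infty$, and $Z'=O$ if $p=\infty$.*

*Proof.* For $s>0$ and $z\in\mathbb Z^d$, put $\varphi_z(y)=sB^{-1/2}(z+y)$. Consider only those cells $\varphi_z(U)$ that meet $Z$. Let $N_s$ be their number and $Z^s$ their union. As $s\to0$, the set $Z^s\supset Z$ eventually lies in any given neighbourhood of $Z$. Since $Z$ is compact,
$$|Z^s|\to|Z|,\qquad N_s\sim|Z|\sqrt{\det B}\,s^{-d},\qquad s^2N_s^{2/d}|Z^s|^{1/p}\to\beta. \tag{4}$$

Pick $x_z\in Z\cap\varphi_z(U)$ and put $A_z=B^{-1/2}\nabla^2f(x_z)B^{-1/2}$. By regularity, $s^{-2}f\circ\varphi_z$ equals $q_{A_z}$ plus an affine function plus $o(1)$ on $U$, uniformly in $z$. By (E2),
$$e[f,\varphi_z(Y)]\circ\varphi_z=s^2\big(e[q_{A_z},Y]+o(1)\big)\quad\text{on }U, \tag{5}$$
uniformly in $z$ and in all sets $Y$ with $\operatorname{vert}U\subset Y\subset U$.

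*Part 1.* Fix such a finite $Y$ with $(\#Y)^{2/d}\|e[q,Y]\|_p\le c+\eta$. Define $s=s(n)$ by $\#Y\,|Z|\sqrt{\det B}\,s^{-d}=tn$, and let $V_n=\bigcup_z\varphi_z(Y)$. Then $\#V_n\le N_s\#Y\sim tn$. Since $A_z\le\mathrm{Id}$, (5) and (E3) give
$$\|e[f,V_n]\|_{L_p(Z^s)}\le s^2|Z^s|^{1/p}\big(\|e[q,Y]\|_p+o(1)\big).$$
Now apply (4).

*Part 2.* By Lemma 5 and the monotonicity of $a_k^0$, there is $k_0\ge1$ such that
$$a_k^0\ge(c-\eta)(k+k_0)^{-2/d}\quad\text{for all }k\ge0.$$
Define $s$ by $k_0|Z|\sqrt{\det B}\,s^{-d}=\eta n/2$. For large $n$ we have $Z^s\subset O$ and $k_0N_s\le\eta n$.

Let $Y_z=\partial U\cup(\varphi_z^{-1}(X_n)\cap\operatorname{int}U)$, and let $k_z=\#(Y_z\cap\operatorname{int}U)$. Then $\sum_z(k_z+k_0)\le(t_n+\eta)n$. Define $u$ almost everywhere on $Z^s$ by $u\circ\varphi_z=s^2e[q,Y_z]$. Lemma 4, (5), (E3) and $A_z\ge\mathrm{Id}$ give
$$e[f,X_n]\ge u-o(s^2),\qquad 0\le u\le ds^2/8\qquad\text{a.e. on }Z^s.$$
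By (3) with all $b_z=1$, and then by (4),
$$\|u\|_{L_p(Z^s)}\ge s^2\Big(\frac{|Z^s|}{N_s}\Big)^{1/p}\frac{(c-\eta)N_s^{1/\tau}}{((t_n+\eta)n)^{2/d}}=\frac{(c-\eta)(\beta+o(1))}{((t_n+\eta)n)^{2/d}}.$$
Here $s^2$ is a constant multiple of $n^{-2/d}$, so the term $o(s^2)$ is negligible. For $p<\infty$ we also have $\|u\|_{L_p(Z^s\setminus Z)}=o(s^2)$, because $|Z^s\setminus Z|\to0$. ∎

A *system* is a finite family $(Z_i,B_i,w_i)$ of disjoint regular sets, positive definite matrices and positive numbers. Its *value* is
$$\mathcal S=\sum b_i^\tau,\qquad b_i=w_i(\det B_i)^{1/d}|Z_i|^{1/\tau}.$$
It is a *lower* system if $\nabla^2f\ge B_i$ and $\Omega\ge w_i$ on each $Z_i$. It is an *upper* system if the reverse inequalities hold.

**Lemma 7.** *If $0<I\le\infty$, the supremum of the values of lower systems is $I$. If $I<\infty$ and $\eta>0$, there is an upper system with $\mathcal S\le I+\eta$ and $|D\setminus\bigcup Z_i|<\eta$.*

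*Proof.* Let $r_j(x)$ be the supremum of the absolute Taylor remainder at $x$ divided by $|y|^2$, over $0<|y|<1/j$ with $x+y\in\operatorname{int}D$. Rational $y$ suffice, so $r_j$ is measurable. By Alexandrov's theorem, $r_j\to0$ almost everywhere. The theorems of Egorov and Lusin give a regular set $Z$, with $|D\setminus Z|$ arbitrarily small, on which $\nabla^2f$ and $\Omega$ are continuous.

Given $\delta>0$, intersect $Z$ with finitely many disjoint small closed cubes that cover $Z$ up to measure $\delta$. Discard the null pieces and call the others $Z_i$. If the cubes are small enough, $\nabla^2f$ (in operator norm) and $\Omega$ oscillate by less than $\delta$ on each $Z_i$. Choose $x_i\in Z_i$ and put
$$B_i=\nabla^2f(x_i)\pm\delta\,\mathrm{Id},\qquad w_i=\Omega(x_i)\pm\delta .$$
With the minus sign, also discard the pieces where $B_i$ is not positive definite or $w_i\le0$. On those pieces the integrand of $I$ tends to zero uniformly as $\delta\to0$.

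This gives an upper and a lower system. As $\delta\to0$, both values tend to the integral over $Z$ of the integrand of $I$. ∎

**Proof of the lower bound.** We claim that
$$\liminf n^{2/d}E_n^0\ge c\,I^{1/\tau}. \tag{6}$$
Assume $I>0$. Fix a lower system with $m$ pieces and a small $\eta>0$. Choose disjoint open neighbourhoods $O_i\subset\operatorname{int}D$ of the sets $Z_i$. In case (B), choose them so that $\Omega\ge(1-\eta)w_i$ on $O_i$.

Let $X_n=V_n\cup\partial D$ with $\#V_n\le n$. The numbers $\#(X_n\cap O_i)/n$ sum to at most $1$. Lemma 6(2) and (3) give
$$\liminf n^{2/d}\|\Omega\,e[f,X_n]\|_p\ge(1-\eta)(c-\eta)\,\mathcal S^{1/\tau}(1+m\eta)^{-2/d}.$$
Let $\eta\to0$ and apply Lemma 7. ∎

## 4. Repairing the error on a small set

For an axis-parallel box $R$, let $2R$ be the concentric box with doubled sides.

**Lemma 8 (repair).** *Let $2R\subset\operatorname{int}D$. Suppose that $f$ oscillates by at most $\mu_k$ on every segment in $2R$ parallel to the $k$-th axis. Let $V$ be finite with $\operatorname{vert}D\subset V\subset D$. Let $a\ge0$ and $h>0$, and put*
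$$\mathcal B=\{x\in2R:\ e[f,V](x)>a\}.$$
*Then there is $W\subset2R$ such that $e[f,V\cup W]\le a+4h$ on $R$ and*
$$\#W\le C_d\Big(\frac{|\mathcal B|}{|R|}\Big)^{1/2}\prod_{k=1}^d\Big(1+\frac{\mu_k+a}h\Big)^{1/2},$$
*where $C_d$ depends only on $d$.*

*Proof.* After rescaling the coordinates, $R=[-1,1]^d$ and $Q:=2R=[-2,2]^d$. Let $\mathbf e_k$ be the coordinate vectors. Put
$$M_k=\mu_k+a+5h,\qquad G=\prod_k[-M_k,M_k].$$
For $\xi\in\mathbb R^d$, let $\ell_\xi$ be the largest affine function with gradient $\xi$ that is at most $f$ on $Q$. Then $g_\xi=f-\ell_\xi$ is continuous and convex on $Q$, with minimum $0$. For $V\subset X\subset D$, say that $X$ *misses* $\xi$ if $f_X>\ell_\xi+a+4h$ everywhere on $Q$.

*Step 1. If $X$ misses no $\xi\in G$, then $e[f,X]\le a+4h$ on $R$.*

Suppose $e[f,X](x)>a+4h$ for some $x\in R$. Let $L_0$ and $L_1$ be supporting affine functions at $x$ of $f$ and $f_X$ respectively. For $t\in[0,1]$, the function $L_t=(1-t)L_0+tL_1$ satisfies $L_t\le f_X$ and $L_t(x)\ge f(x)$. Since $x\pm\mathbf e_k\in Q$, we have $|\partial_kL_0|\le\mu_k$. Thus $\nabla L_0\in G$.

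If $\xi=\nabla L_1\in G$, then the constant $L_1-\ell_\xi$ is at least $L_1(x)-f(x)>a+4h$. So $X$ misses $\xi$.

Otherwise $\xi=\nabla L_t\in\partial G$ for some $t$, say $\xi\cdot(\pm\mathbf e_k)=M_k$. Then the constant $L_t-\ell_\xi$ is at least
$$L_t(x\pm\mathbf e_k)-f(x\pm\mathbf e_k)\ge M_k-\mu_k>a+4h.$$
Again $X$ misses $\xi$.

*Step 2. A greedy construction.*

Start with $X_0=V$. As long as $X_{i-1}$ misses some $\xi_i\in G$, write $\ell_i=\ell_{\xi_i}$ and $g_i=g_{\xi_i}$, and consider the convex body $S_i=\{x\in Q:g_i(x)\le h\}$. By John's theorem there are a point $y_i$ and an origin-centred ellipsoid $\mathcal E_i$ with
$$y_i+\mathcal E_i\subset S_i\subset y_i+d\,\mathcal E_i.$$
Put $X_i=X_{i-1}\cup\{y_i\}$.

On $S_i$ we have $f_V\ge f_{X_{i-1}}>\ell_i+a+4h>f+a$. Also $f_{X_{i-1}}(y_j)=f(y_j)$ for $j<i$. Hence
$$S_i\subset\mathcal B,\qquad g_i(y_j)>4h\quad(j<i). \tag{7}$$
With $\mathcal E_i^\circ$ the polar ellipsoid, define
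$$P_i=y_i+\tfrac12\mathcal E_i,\qquad P_i^*=\xi_i+\tfrac h{4d}\mathcal E_i^\circ .$$

*Step 3. The sets $P_i$ are pairwise disjoint.*

Suppose $z\in P_i\cap P_j$ with $j<i$. The affine function $\alpha=\ell_j+h-\ell_i=h+g_i-g_j$ satisfies $\alpha\ge g_i\ge0$ on $S_j$, and $\alpha(z)\le2h$. Since $2z-y_j\in S_j$,
$$g_i(y_j)\le\alpha(y_j)=2\alpha(z)-\alpha(2z-y_j)\le4h.$$
This contradicts (7).

*Step 4. The sets $P_i^*$ lie in $2G$ and are pairwise disjoint.*

Let $\xi=\xi_i+\zeta\in P_i^*$, and choose $x_i\in Q$ with $g_i(x_i)=0$. Since $S_i-S_i\subset2d\,\mathcal E_i$, we have $|\zeta\cdot(x-x_i)|\le h/2$ on $S_i$. If $x\in Q\setminus S_i$, then $x_i+\frac h{g_i(x)}(x-x_i)\in S_i$ by convexity. Therefore
$$|\zeta\cdot(x-x_i)|\le\tfrac12\max\{h,g_i(x)\}\qquad(x\in Q). \tag{8}$$
One of the points $x_i\pm\mathbf e_k$ lies in $Q$, and $g_i\le\mu_k+M_k\le2M_k$ there. By (8), $|\zeta\cdot\mathbf e_k|\le M_k$. So $P_i^*\subset2G$.

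Next, $g_\xi(x)=g_i(x)-\zeta\cdot(x-x_i)+\gamma$ for a constant $\gamma$. Since $\min_Qg_\xi=0$, (8) gives $0\le\gamma\le h/2$. Using (8) again,
$$g_\xi\le2h\ \text{ on }S_i,\qquad g_\xi\ge\tfrac12g_i\ \text{ on }Q\setminus S_i.$$
Suppose $\xi\in P_i^*\cap P_j^*$ with $j<i$. The first inequality, applied with index $j$, gives $g_\xi(y_j)\le2h$. The second, with index $i$, together with (7), gives $g_\xi(y_j)>2h$. This is a contradiction.

*Step 5. Counting.*

We have $|P_i||P_i^*|=\upsilon_d^2(h/(8d))^d$. After $m$ steps, (7), Steps 3 and 4 and the Cauchy–Schwarz inequality give
$$m\,\upsilon_d\Big(\frac h{8d}\Big)^{d/2}=\sum_{i\le m}\sqrt{|P_i||P_i^*|}\le\sqrt{|\mathcal B|\,|2G|}=\Big(4^d|\mathcal B|\prod_kM_k\Big)^{1/2}.$$
So the construction stops within the stated number of steps. By Step 1, $W=\{y_i\}$ has the required property. ∎

The next lemma deals with the boundary of $D$.

**Lemma 9.**

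1. *For each $0<\rho<\infty$ there is $C$ such that, for all large $n$, some $V\supset\operatorname{vert}D$ with $\#V\le n$ satisfies $\|e[f,V]\|_{L_\rho(D)}\le Cn^{-2/d}$.*
2. *If $\int_0^1\sqrt{\omega_f(t)}\,dt/t<\infty$, the same holds for $\rho=\infty$. Moreover, for each $\delta>0$ there is then a compact $D_0\subset\operatorname{int}D$ such that, for all small $\varepsilon>0$, some $V\supset\operatorname{vert}D$ with $\#V\le\delta\varepsilon^{-d/2}$ satisfies $e[f,V]\le\varepsilon$ on $D\setminus D_0$.*

*Proof.* Every point of a simplex has a relative neighbourhood that is a parallelotope. To see this, drop a barycentric coordinate that is positive at the point, and take a small box in the remaining coordinates. By triangulation and compactness, $D$ is therefore a finite union of parallelotopes. By (E1) we may treat these separately, and take the unions of the resulting sets $V$ and of the resulting sets $D_0$. The hypotheses are affinely invariant, so assume $D=U$.

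The *intervals of level $j\ge1$* are $[2^{-j-1},2^{-j}]$ and its reflection about $1/2$. A *box of level $\mathbf j=(j_1,\dots,j_d)$* is a product of intervals of these levels. Put $|\mathbf j|=\sum j_k$. The $2^d$ boxes of level $\mathbf j$ have total volume $2^{-|\mathbf j|}$. Their doubles lie in $\operatorname{int}U$ and have sides $2^{-j_k}$. The boxes of all levels cover $\operatorname{int}U$. Below, Lemma 8 is always applied with $a=0$, starting from the vertices of the cube, and with the trivial bound $|\mathcal B|\le2^d|R|$.

*Part 1.* The function $f$ is bounded above by its maximum at the vertices, and below by a supporting affine function. So we may assume that its oscillation is at most $1$.

Let $0<\varepsilon<1$ and $h_{\mathbf j}=\varepsilon2^{|\mathbf j|/(2\rho)}$. On each box with $h_{\mathbf j}\le1$, apply Lemma 8 with $h=h_{\mathbf j}$ and $\mu_k=1$. On the other boxes, the vertices of $U$ already give error at most $1<h_{\mathbf j}$. The resulting set $V$ satisfies
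$$\#V\le2^d+C\sum_{\mathbf j}h_{\mathbf j}^{-d/2}\le C'\varepsilon^{-d/2},\qquad\int_Ue[f,V]^\rho\le\sum_{\mathbf j}2^{-|\mathbf j|}(4h_{\mathbf j})^\rho\le C'\varepsilon^\rho .$$
Take $\varepsilon=(C'/n)^{2/d}$.

*Part 2.* Put $\omega_j=\omega_f(2^{-j})+2^{-j}$ and $\sigma_m=\sum_{j\ge m}\sqrt{\omega_j}$. By hypothesis $\sigma_1<\infty$, so $\sigma_m\to0$. Fix $m\ge1$ and let
$$U_m=\{x\in U:\operatorname{dist}(x,\partial U)\le2^{-m}\}.$$
For small $h$, let $J\ge m$ be the largest index with $\omega_J\ge h$. Put $\gamma=2^{-J-1}$, so that $\omega_f(\gamma)<h$.

Apply Lemma 8 with $\mu_k=\omega_{j_k}$ to each box with $m\le\max_kj_k\le J$. Each such box costs at most $Ch^{-d/2}\prod_k\sqrt{\omega_{j_k}}$ points. On every proper face of $U$ of positive dimension, do the same, in that dimension, for all boxes with $\max_kj_k\le J$. Together with $\operatorname{vert}U$, this gives a set $V$ with
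$$\#V\le C\sigma_1^{d-1}\sigma_mh^{-d/2}+O(h^{-(d-1)/2}),$$
where $C$ depends only on $d$.

Let $x\in U_m$. Round each coordinate of $x$ in $(0,\gamma)$ to $0$ or $\gamma$, and each coordinate in $(1-\gamma,1)$ to $1-\gamma$ or $1$, in all possible ways. Then $x$ is a convex combination of the rounded points $x'$. Each $x'$ is a vertex of $U$ or lies in a treated box. Hence
$$f_V(x')\le f(x')+4h\le f(x)+(d+4)h.$$
By convexity of $f_V$, we get $e[f,V]\le(d+4)h$ on $U_m$.

Since $U_1=U$, the choice $m=1$ gives the first assertion. Taking $m$ large and $D_0=[2^{-m},1-2^{-m}]^d$ gives the second. ∎

## 5. The upper bound

In case (A), fix $\rho<\infty$ with $\gamma:=\frac1p-\frac1r-\frac1\rho>0$. In both cases, Lemma 9 and Hölder's inequality give $E_n=O(n^{-2/d})$. Hence $I<\infty$ by (6).

In case (B) we may assume $\Omega>0$. Indeed, we can replace $\Omega$ by $\Omega+\theta$ and let $\theta\downarrow0$, using dominated convergence.

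Fix $0<\delta<1/3$ and put
$$\Lambda=(c+\delta)(I+\delta)^{1/\tau}(1-3\delta)^{-2/d}.$$
Let $0<\eta<\min(\delta,c)$. Take an upper system as in Lemma 7, and let $Z=\bigcup Z_i$. Apply Lemma 6(1) to each $Z_i$ with $t_i=(1-3\delta)b_i^\tau/\mathcal S$, and take the union of the resulting sets. By (E1) and the equality case of (3), for large $n$ we obtain $V_n$ with
$$\#V_n\le(1-2\delta)n,\qquad\|\Omega\,e[f,V_n]\|_{L_p(Z)}\le\Lambda n^{-2/d},\qquad|D\setminus Z|<\eta. \tag{9}$$

**Case (A).** Lemma 9(1) gives $V_n'\supset\operatorname{vert}D$ with $\#V_n'\le\delta n$ and, by Hölder's inequality,
$$\|\Omega\,e[f,V_n']\|_{L_p(D\setminus Z)}\le C\|\Omega\|_r\,\eta^\gamma(\delta n)^{-2/d}.$$
Here $C$ does not depend on $\eta$. The set $V_n\cup V_n'$ has at most $n$ points and satisfies both error bounds. Letting $n\to\infty$ and then $\eta\to0$ gives $\limsup n^{2/d}E_n\le\Lambda$.

**Case (B).** Put $\varepsilon=\Lambda n^{-2/d}$. Lemma 9(2) gives a compact $D_0\subset\operatorname{int}D$, independent of $\eta$ and $n$, and for large $n$ a set $V_n'\supset\operatorname{vert}D$ with
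$$\#V_n'\le\delta n,\qquad\Omega\,e[f,V_n']\le\varepsilon\ \text{ on }D\setminus D_0.$$
Cover $D_0$ by finitely many cubes $R$ with $2R\subset\operatorname{int}D$ and $\max_{2R}\Omega\le(1+\delta)w_R$, where $w_R=\min_{2R}\Omega$. This cover is also independent of $\eta$ and $n$.

On each $R$, apply Lemma 8 with $V=V_n\cup V_n'$, $a=\varepsilon/w_R$ and $h=\delta a$. On the set $\mathcal B$ we have $\Omega\,e[f,V_n]>\varepsilon$, so $|\mathcal B|<\eta$ by (9). The total number of added points is therefore at most $C\sqrt\eta\,n$, with $C$ independent of $\eta$ and $n$.

Choose $\eta$ so that $C\sqrt\eta\le\delta$. The final set has at most $n$ points, and its weighted error is at most $(1+\delta)(1+4\delta)\varepsilon$ on all of $D$.

In both cases, letting $\delta\to0$ gives $\limsup n^{2/d}E_n\le cI^{1/\tau}$. Together with (6) and $E_n^0\le E_n$, this proves Theorem 1, for $E_n^0$ as well as for $E_n$. ∎

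The applications use the following version for several polytopes.

**Lemma 10.** *Consider finitely many triples $(D_i,f_i,\Omega_i)$ as in Theorem 1, with integrals $I_i$ and errors $E_n(i)$, $E_n^0(i)$. Then both*
$$\min_{\sum n_i\le n}\big\|(E_{n_i}(i))_i\big\|_{\ell_p}\quad\text{and}\quad\min_{\sum n_i\le n}\big\|(E^0_{n_i}(i))_i\big\|_{\ell_p}$$
*equal $\big(c\,(\sum I_i)^{1/\tau}+o(1)\big)n^{-2/d}$.*

*Proof.* For the upper bound take $n_i=\lfloor t_in\rfloor$, where $\sum t_i=1$ and $t_i$ is proportional to $I_i+\delta$. For the lower bound replace each $n_i$ by $n_i+\lceil\delta n\rceil$, which can only decrease the errors. In both cases apply Theorem 1 and (3), and let $\delta\to0$. ∎

## 6. Proof of Theorem 2

Summing angles shows that a planar triangulation with $N$ triangles has at most $N/2$ interior vertices, and at least $N/2$ vertices in all. Fix a triangulation $D_1,\dots,D_m$ of $D$. The function $f$ is convex on each $D_i$.

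Let $\mathcal T$ be any triangulation of $D$ with $N$ triangles and vertex set $V$. By Lemma 4,
$$\Pi_{\mathcal T}f\ge f_{(V\cap\operatorname{int}D_i)\cup\partial D_i}\quad\text{on }\operatorname{int}D_i.$$
Since $\sum_i\#(V\cap\operatorname{int}D_i)\le N/2$, Lemma 10 gives $\liminf NR_N\ge2cI^{1/\tau}$.

Conversely, triangulate the $D_i$ as in Lemma 10, with at most $N/2$ vertices in total. Whenever a vertex lies in the interior of an edge of a neighbouring triangle, split that triangle by joining this vertex to the opposite corner. This yields a triangulation of $D$ with no new vertices, hence with at most $N$ triangles. Splitting triangles at boundary edges raises the count to exactly $N$. Subdividing a triangle never increases the interpolation error of a convex function. Thus $NR_N\to2cI^{1/\tau}$.

It remains to compute $c=c_{2,p}$. The error of $q$ on a triangle $T$ is at least $\frac12C_p^+|T|^{1/\tau}$. A triangulation of $U$ with $n$ vertices has at most $2n$ triangles. So (3), with all $t_T=1$, gives $a_n\ge C_p^+/(4n)$.

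For the reverse inequality, let $T$ be a triangle of unit area on which $x^2+y^2$ has error $C$. Take the lattice tiling of the plane by translates of $\pm sT$. As $s\to0$, it has $n\sim1/(2s^2)$ vertices in $\operatorname{int}U$. By Lemma 4, $a_n^0\le(\frac12C+o(1))s^2$. Lemma 5 now gives $c\le C/4$. Hence $c=C_p^+/4$. ∎

## 7. Proof of Theorem 3

Let $\Sigma$ be the boundary of $[-1,1]^{d+1}$, and let $g:\mathbb R^{d+1}\to\mathbb R$ be convex and positively homogeneous of degree one. For finite $X\subset\Sigma$ put
$$\hat g_X(y)=\inf\Big\{\sum\lambda_ig(v_i):\ v_i\in X,\ \lambda_i\ge0,\ \sum\lambda_iv_i=y\Big\}.$$
On each facet $F$ of the cube, $f=g|_F$ is convex and Lipschitz. With interior and boundary taken relative to the hyperplane of $F$, we claim that
$$f_{(X\cap\operatorname{int}F)\cup\partial F}\le\hat g_X\le f_{X\cap F}\quad\text{on }\operatorname{int}F. \tag{10}$$

The right inequality is clear. For the left one, let $y=\sum\lambda_iv_i\in\operatorname{int}F$. After subtracting a linear function, we may assume $g\ge0$ and $g(y)=0$. Let $t_i\in(0,1]$ be maximal such that $v_i'=y+t_i(v_i-y)$ lies in the cone over $F$. Then $g(v_i')\le t_ig(v_i)$, and
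$$\sum\frac{\lambda_i}{t_i}v_i'=\theta y,\qquad\theta=1+\sum\lambda_i(t_i^{-1}-1)\ge1 .$$
Each $v_i'$ is a nonnegative multiple of a point of $(X\cap\operatorname{int}F)\cup\partial F$. So $y$ is a nonnegative combination of such points, and the corresponding combination of values of $g$ is at most $\sum\lambda_ig(v_i)$. The coefficients sum to $1$, because $F$ lies in a hyperplane that misses the origin. This proves (10).

By (10) and Lemma 10, for every continuous $\Omega>0$ on $\Sigma$,
$$\lim_{n\to\infty}n^{2/d}\inf_{\#X\le n}\|\Omega(\hat g_X-g)\|_{L_p(\Sigma)}=c_{d,p}\Big(\sum_F\int_F\big(\Omega(\det\nabla^2f)^{1/d}\big)^\tau\Big)^{1/\tau}. \tag{11}$$
In the computations below we write $F=\{(x,1):x\in[-1,1]^d\}$. Then $g(x,t)=tf(x/t)$ on the cone over $F$. So if $f$ has a second-order expansion at $x$, then $g$ has one at every point of the open ray through $(x,1)$.

**Part 1.** Assume $0\in\operatorname{int}K$, and let $g$ be the gauge of $K$. Let $P\subset K$ be a polytope with $0\in\operatorname{int}P$ and gauge $g_P$. Integration along rays gives
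$$|K\setminus P|=\frac1{d+1}\int_\Sigma\big(g^{-d-1}-g_P^{-d-1}\big).$$
By the mean value theorem,
$$\int_\Sigma g_P^{-d-2}(g_P-g)\le|K\setminus P|\le\int_\Sigma g^{-d-2}(g_P-g). \tag{12}$$
Let $\Lambda$ be the limit in (11) for $p=1$ and $\Omega=g^{-d-2}$.

If $X$ has finite error in (11), then $X$ positively spans $\mathbb R^{d+1}$, and $\hat g_X$ is the gauge of $\operatorname{conv}\{v/g(v):v\in X\}\subset K$. Thus $\limsup n^{2/d}v_n(K)\le\Lambda$.

In particular, optimal polytopes $P_n$ satisfy $|K\setminus P_n|\to0$. So they converge to $K$ in the Hausdorff metric, and $g_{P_n}\to g$ uniformly on $\Sigma$. Let $X_n$ be the radial projection to $\Sigma$ of the vertices of $P_n$. Since $g\le1$ at these vertices, $g_{P_n}\ge\hat g_{X_n}$. The left inequality in (12) now gives $n^{2/d}v_n(K)\to\Lambda$, where
$$\Lambda=c_{d,1}\Big(\sum_F\int_Ff^{-d}(\det\nabla^2f)^{1/(d+2)}dx\Big)^{(d+2)/d}.$$

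It remains to identify the integral. Let $f$ have a second-order expansion at $x$. Put $y=(x,1)/f(x)\in\partial K$ and $\nu=\nabla g(y)/|\nabla g(y)|$. Near $y$, write $\partial K$ as $\{y+w-\psi(w)\nu:w\in\nu^\perp\}$. Expanding the equation $g=1$ gives
$$\psi(w)=\frac{w\cdot\nabla^2g(y)w}{2|\nabla g(y)|}+o(|w|^2),\qquad\text{so}\qquad\kappa(y)=\frac{\det(\nabla^2g(y)|_{\nu^\perp})}{|\nabla g(y)|^d}.$$

Let $\pi:\mathbb R^d\times\{0\}\to\nu^\perp$ be the projection along $y$. Since $y\cdot\nabla g(y)=1$, its Jacobian is
$$J=\frac{y_{d+1}}{y\cdot\nu}=\frac{|\nabla g(y)|}{f(x)}.$$
The form $\nabla^2g(y)$ has $y$ in its kernel and restricts to $f(x)\nabla^2f(x)$ on $\mathbb R^d\times\{0\}$. Hence $f^d\det\nabla^2f=J^2|\nabla g|^d\kappa$, that is, $\kappa=J^{-d-2}\det\nabla^2f$.

The map $x\mapsto y$ is bi-Lipschitz with differential $\pi/f(x)$. By the area formula, $d\sigma=f^{-d}J\,dx$. Therefore
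$$\kappa^{1/(d+2)}d\sigma=f^{-d}(\det\nabla^2f)^{1/(d+2)}dx .$$
This proves (2) for every $K$, with the constant $c_{d,1}$. Comparing with Gruber's theorem for the ball shows that $c_{d,1}=\mathrm{del}_d/2$.

**Part 2.** Take $g=h_K$. By linear programming duality, $\hat g_X$ is the support function of
$$P_X=\{z:\ z\cdot v\le h_K(v)\text{ for all }v\in X\}\supset K.$$
This set is bounded whenever the error in (11) is finite. Conversely, every polytope $P\supset K$ with at most $n$ facets contains some $P_X$ with $\#X\le n$.

For $v=(x,1)$ and $u=v/|v|$ we have $du=|v|^{-d-1}dx$. So the quantity in Part 2 is the left side of (11) with $\Omega(v)=|v|^{-1-(d+1)/p}$.

The form $\nabla^2h_K(u)$ has $u$ in its kernel and restricts to $|v|\nabla^2f(x)$ on $\mathbb R^d\times\{0\}$. The projection of this hyperplane onto $u^\perp$ has Jacobian $1/|v|$. Hence $s_K(u)=|v|^{d+2}\det\nabla^2f(x)$. Since $1+\frac{d+1}p+\frac{d+2}d=\frac{d+1}\tau$, we obtain
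$$\big(\Omega(\det\nabla^2f)^{1/d}\big)^\tau dx=s_K^{\tau/d}|v|^{-d-1}dx=s_K^{\tau/d}du .$$
Now (11) is the assertion. ∎

## 8. Continuity is not enough for $p=\infty$

On $U$, let $\Omega=1$ and
$$f(x)=q(x)+\sum_{j\ge1}j^{-3/2}(1-4^jx_1)_+ .$$
This function is continuous and convex, and $\nabla^2f=\mathrm{Id}$ almost everywhere. So $I=1$. We show that nevertheless $n^{2/d}E_n\to\infty$ for $p=\infty$.

Suppose $e[f,V]\le\varepsilon$ on $U$, with $\varepsilon$ small. At each $y\in U$ with $y_1=4^{-j}$, there is a supporting affine function $\ell$ with
$$f(x)-\ell(x)\ge q(x-y)+\tfrac12j^{-3/2}4^j|x_1-4^{-j}|.$$
Since $f_V(y)\le\ell(y)+\varepsilon$, some $v\in V$ has $f(v)-\ell(v)\le\varepsilon$. For $j\le(4\varepsilon)^{-2/3}$ this forces
$$|v_1-4^{-j}|\le\tfrac124^{-j},\qquad|v-y|\le\sqrt{2\varepsilon}.$$
Let $j$ vary in this range, and let $(y_2,\dots,y_d)$ run through a grid of spacing $3\sqrt\varepsilon$. The resulting points $v$ are distinct. Hence $\#V\ge c'\varepsilon^{-2/3-(d-1)/2}=c'\varepsilon^{-d/2-1/6}$ for some $c'>0$, which proves the claim.
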